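\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\newcommand{\cM}{\mathcal{M}}

\title{Transition probabilities of the ASEP with two open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we obtain an explicit contour integral formula for the transition probabilities of the asymmetric simple exclusion process on an interval with two open boundaries. The formula allows any asymmetry $0<q<1$, injection and removal at both ends, and arbitrary initial and final configurations. It also records the current. We encode the dynamics in two rows of stochastic vertices closed by U-turns, and use Demazure-Lusztig operators of type C to write every configuration as a polynomial in the transfer matrix. As applications, we prove completeness of the Bethe ansatz for the homogeneous chain, and we prove the formula of Gorissen, Lazarescu, Mallick and Vanderzande for the current cumulants in the maximal current phase.
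\end{abstract}

\section{Introduction}

Starting with the work of Sch\"utz (\cite{Sch}) and of Tracy and Widom (\cite{TW1}), the Bethe ansatz has produced exact transition probabilities for a number of interacting particle systems. The main example is the asymmetric simple exclusion process (ASEP). On the line, its transition probability is a contour integral with one variable for each particle. A formula of this kind on a ring was found by Liu, Saenz and Wang (\cite{LSW}).

A more recent series of works treats the half-line with one reservoir, where the number of particles is not conserved. We refer the reader to \cite{TW2,BC,GGMW,GGGMW} for the ASEP, and to \cite{GMRW} for Pfaffian formulas in the totally asymmetric case.

The ASEP on an interval with two reservoirs, or ``open ASEP'', is a basic model of a system driven out of equilibrium. Its stationary measure has been known since \cite{DEHP}. Its spectrum has been studied by Bethe ansatz in \cite{GE,CYSW,Nep,KMN,ABGP}, and the long-time statistics of its current in \cite{GLMV,LP}. Much less is known at finite time. In the totally asymmetric case there are combinatorial expansions (\cite{DZ}) and late-time corrections to stationarity (\cite{Pro}). When particles jump in both directions, we know of no closed formula for the transition probabilities.

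This paper gives such a formula, with all five parameters present (Theorem \ref{Main}). For $N$ sites it is an $N$-fold integral over a torus. The denominator is a product of $N$ explicit quadratic polynomials. The numerator contains a right and a left eigenfunction, each given by an $N$-fold residue. No algebraic equation has to be solved to evaluate it.

The method comes from Zhong's stochastic symplectic ice (\cite{Zho}). There, a row of stochastic vertices moving right is joined by a U-turn to a row moving left. The Yang-Baxter, reflection and fish relations then show that changing a boundary condition acts on the partition function by a Demazure-Lusztig operator of type C in the spectral parameters. We apply this idea to a pair of rows with a U-turn at each end. A spectral line that is reflected at both ends contributes one factor of the transfer matrix. As a result, words in Demazure-Lusztig operators express every configuration as an explicit polynomial in the transfer matrix, applied to one fixed vector. The pairing of two such polynomials turns out to be a residue.

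Several ingredients are due to others. The double-row transfer matrix is Sklyanin's (\cite{Skl}), and its functional equations at the inhomogeneities appear in \cite{CYSW,KMN}. We rederive them in the normalization we need. Exchange relations of type C were used for the stationary state in \cite{Can} and for its deformation by the current in \cite{FV}. Generating a basis from one vector with the transfer matrix is the idea of \cite{MN}. Viewing a Bethe algebra as the coordinate ring of a finite scheme follows \cite{MTV}. What we add is the explicit form of the eigenfunctions in the configuration basis, their orthogonality relation, and the resulting formula, all for the homogeneous chain.

There are two applications. The inhomogeneous $T$-$Q$ equation of \cite{CYSW,Nep} was shown in \cite{KMN} to be complete for generic inhomogeneities. Theorem \ref{Spec} treats the homogeneous chain, which is the one relevant to the ASEP. Theorem \ref{Cum} proves the parametric formula for the current cumulants given in \cite{GLMV} and derived by a $Q$-operator method in \cite{LP}. We do not extract large $N$ asymptotics from Theorem \ref{Main} here.

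Section \ref{S2} sets up the lattice model and its functional equations. Section \ref{S3} states and proves the formula for the transition probabilities. Section \ref{S4} contains the applications.

\section{The open ASEP and its U-turn lattice model}\label{S2}

In this section, we attach a commuting family of matrices to the open ASEP. Section \ref{S21} defines the process. Sections \ref{S22} and \ref{S23} give the local relations, and Section \ref{S24} derives the functional equations.

\subsection{The model}\label{S21}

Fix $N\geq1$, $0<q<1$, $\alpha,\beta>0$ and $\gamma,\delta\geq0$, and put $\rho=\delta/\beta$. A configuration is an element $\eta\in\{0,1\}^N$, where $1$ denotes a particle. Particles jump to an empty neighboring site at rate $1$ to the right and at rate $q$ to the left. At site $1$ they enter at rate $\alpha$ and leave at rate $\gamma$. At site $N$ they leave at rate $\beta$ and enter at rate $\delta$. Let $\eta(t)$ be the configuration at time $t$, and let $J(t)$ be the net number of particles that have entered through the left boundary.

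Each site carries a copy of $\mathbb C^2$ with basis $|0\rangle,|1\rangle$. Rows of matrices are indexed by initial states. Let $M$ be the matrix on two sites whose nonzero entries are
\[
M(10,01)=-M(10,10)=1,\qquad M(01,10)=-M(01,01)=q .
\]
For $1\le i<N$, let $M_i$ be $M$ acting on sites $i,i+1$. For $\zeta\in\mathbb C\setminus\{0\}$, let
\[
M_0=\begin{pmatrix}-\alpha&\alpha\zeta\\ \gamma/\zeta&-\gamma\end{pmatrix},\qquad
M_N=\begin{pmatrix}-\delta&\delta\\ \beta&-\beta\end{pmatrix}
\]
act on sites $1$ and $N$, respectively. With $L=M_0+M_1+\cdots+M_N$, we have
\begin{equation}\label{FK}
\mathbb E_\eta\big[\zeta^{J(t)}1_{\eta(t)=\eta'}\big]=\langle\eta|e^{tL}|\eta'\rangle .
\end{equation}

\subsection{The R-matrix, the Yang-Baxter equation and the reflection equation}\label{S22}

We put
\[
\xi(w)=\frac{1-w}{1-qw},\qquad
\begin{aligned}
\kappa_0(w)&=\alpha+(1-q-\alpha+\gamma)w-\gamma w^2,\\
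\kappa_N(w)&=\beta+(1-q-\beta+\delta)w-\delta w^2,
\end{aligned}
\]
so that $\kappa_0(1)=\kappa_N(1)=1-q$. The R-matrix and the two caps are
\[
R_i(w)=1+\xi(w)M_i,\qquad K_0(w)=1+\frac{1-w^2}{\kappa_0(w)}M_0,\qquad K_N(w)=1+\frac{1-w^2}{\kappa_N(w)}M_N .
\]
The following relations are well known (see \cite{CRV,Can,FV}). The parameter $\zeta$ can be removed from each of them by conjugating with $\zeta^{\eta_1+\cdots+\eta_N}$.

\begin{lemma}\label{YBE}
We have $R_i(w)R_i(1/w)=K_0(w)K_0(1/w)=K_N(w)K_N(1/w)=1$, and
\begin{align*}
R_i(x)R_{i+1}(xy)R_i(y)&=R_{i+1}(y)R_i(xy)R_{i+1}(x),\\
R(x/y)K(x)R(xy)K(y)&=K(y)R(xy)K(x)R(x/y),
\end{align*}
where $(R,K)$ is $(R_1,K_0)$ or $(R_{N-1},K_N)$.
\end{lemma}

For $x=(x_1,\dots,x_N)$, let $s_i$ exchange $x_i$ and $x_{i+1}$ when $1\le i<N$. Let $s_0$ invert $x_1$, and let $s_N$ invert $x_N$. To the step $x\to s_ix$ we attach the matrix
\[
K_0(1/x_1)\ \ (i=0),\qquad R_i(x_i/x_{i+1})\ \ (1\le i<N),\qquad K_N(x_N)\ \ (i=N).
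\]
A word in the $s_i$ defines a walk starting at $x$, and we multiply these matrices from left to right along the walk. By Lemma \ref{YBE}, the product depends only on $x$ and on the element of the affine Weyl group of type $C_N$ that the word represents.

\subsection{The fish relation}\label{S23}

We add an auxiliary site $*$ to the left of site $1$. Let $M_*$ and $R_*$ be $M$ and $R$ acting on sites $*,1$. On the auxiliary site, define
\[
D=\begin{pmatrix}1&0\\0&q\end{pmatrix},\qquad
Y=\begin{pmatrix}\frac{\gamma-\alpha}{1+q}&\alpha\zeta\\[2pt] \frac{\gamma}{q\zeta}&\frac{\alpha-\gamma}{1+q}\end{pmatrix},\qquad
\tilde K(w)=\frac{1-qw^2}{\kappa_0(w)}\Big(\frac{a_0(w)}{1-q^2w^2}D+Y\Big),
\]
where $a_0(w)=\frac{\alpha-\gamma}{1+q}(1+qw^2)+(1-q-\alpha+\gamma)w$.

\begin{lemma}\label{fish}
We have $\tr_*[\tilde K(w)R_*(w^2)]=K_0(w)$.
\end{lemma}
\begin{proof}
For a matrix $Z$ on the auxiliary site,
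\[
\tr_*(ZM_*)=\begin{pmatrix}-Z_{11}&Z_{01}\\ qZ_{10}&-qZ_{00}\end{pmatrix}.
\]
Hence $\tr_*(DM_*)=-q$ and $\tr_*(YM_*)=M_0+c$, where $c=\frac{q\alpha+\gamma}{1+q}$. Since $\tr Y=0$, the left side of the lemma is $[a_0(w)+(1-w^2)(M_0+c)]/\kappa_0(w)$. Finally, $a_0(w)+c(1-w^2)=\kappa_0(w)$.
\end{proof}

For $\theta=(\theta_1,\dots,\theta_N)$, the pair of rows joined by the right cap is
\[
U(w;\theta)=R_*(w/\theta_1)R_1(w/\theta_2)\cdots R_{N-1}(w/\theta_N)\,K_N(w)\,R_{N-1}(w\theta_N)\cdots R_1(w\theta_2)R_*(w\theta_1).
\]
Closing it on the left gives the transfer matrix $T(w;\theta)=\tr_*[\tilde K(w)U(w;\theta)]$.

\subsection{Functional equations satisfied by the transfer matrix}\label{S24}

Let $p=(p_1,\dots,p_N)$ be variables. We set
\[
p_{N+1}=\alpha\beta(\zeta-1)+\gamma\delta q^{N-1}(\zeta^{-1}-1),\qquad \omega(w)=\frac{(1-q)^2w}{(1-qw)^2},
\]
and
\begin{equation}\label{Lam}
\Lambda(w;p)=1+\frac{(1-w^2)(1-qw^2)}{\kappa_0(w)\kappa_N(w)}\sum_{k=1}^{N+1}p_k\,\xi(w)^{k-1}\omega(w)^{N+1-k}.
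\end{equation}
The function $\sigma(w)=\xi(w)\xi(1/w)$ is invariant under $w\to1/w$ and has a double zero at $w=1$. We can therefore define quadratic polynomials $P_k(p)$ by the expansion
\begin{equation}\label{Pk}
\Lambda(w;p)\Lambda(1/w;p)=1+4\sum_{k\geq1}P_k(p)\,\sigma(w)^k\qquad(w\to1).
\end{equation}
For example, $P_1=p_1^2+\big(\alpha+\beta+\gamma+\delta+(N-1)(1+q)\big)p_1-p_2$.

\begin{theorem}\label{Func}
There are commuting matrices $\bp=(\bp_1,\dots,\bp_N)$ with $\bp_1=L$ and
\[
P_1(\bp)=\cdots=P_N(\bp)=0 .
\]
\end{theorem}

The matrices are the coefficients of $T(w;1,\dots,1)$, and the theorem is deduced from Propositions \ref{Poly} and \ref{Special}. We call a polynomial $f$, possibly with matrix coefficients, \emph{$n$-balanced} if $f(w)=(qw^2)^nf(1/qw)$. This means that $w^{-n}f(w)$ is a polynomial of degree at most $n$ in $qw+1/w$. The polynomials $w$ and $1+qw^2$ are $1$-balanced, and $(1-w^2)(1-q^2w^2)$ is $2$-balanced. Put
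\begin{gather*}
d(w)=(1-q^2w^2)\kappa_0(w)\kappa_N(w)\prod_{j=1}^N(1-qw\theta_j)(1-qw/\theta_j),\\
d^\vee(w)=-(qw^2)^{N+3}d(1/qw),\qquad \phi(w)=d^\vee(w)/d(w).
\end{gather*}
The polynomial $d^\vee$ is divisible by $(1-w^2)\prod_j(w-\theta_j)(w-1/\theta_j)$, and $\phi(0)=\gamma\delta q^{N-1}/(\alpha\beta)$.

\begin{proposition}\label{Poly}
The matrix $\bL_\theta(w)=T(w;\theta)-\phi(w)$ has the form
\[
\bL_\theta(w)=1+\frac{(1-w^2)(1-qw^2)(1-q^2w^2)}{d(w)}\,\Theta(w),
\]
where $\Theta$ is $N$-balanced, depends continuously on $\theta$, and satisfies $\Theta(0)=p_{N+1}$.
\end{proposition}

We call $\theta$ \emph{generic} if it is close to $(1,\dots,1)$ and its orbit $\mathcal O$ under $s_1,\dots,s_N$ has $2^NN!$ points. For $x\in\mathcal O$, let $G(x)$ be the product of matrices along any walk from $\theta$ to $x$ that uses only $s_1,\dots,s_N$.

\begin{proposition}\label{Special}
Let $\theta$ be generic. For every $x\in\mathcal O$,
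\begin{equation}\label{key}
\bL_\theta(x_1)\,G(x)=G(s_0x)\,K_0(x_1).
\end{equation}
Moreover, $\bL_\theta(1/\theta_j)\bL_\theta(\theta_j)=1$ for all $j$, and the coefficients of $\Theta$ commute.
\end{proposition}

\subsubsection{Proof of Proposition \ref{Poly}}

We clear the denominators of $U$ and build it from the inside out. Put $\hat R(w)=(1-qw)+(1-w)M$. We start with $\kappa_N(w)K_N(w)$. Each step adds a site on the left and conjugates in the sense $Z\mapsto\hat R(w/\vartheta)Z\hat R(w\vartheta)$, where $\vartheta$ is one of the $\theta_j$.

We claim that after $n$ steps the result is $A+(1-w^2)C$, with the following properties:
\begin{itemize}
\item $A$ is $(n+1)$-balanced and acts trivially on the leftmost site;
\item $C$ is $n$-balanced, and $\tr(DC)=0$, where the trace is over the leftmost site.
\end{itemize}
For $n=0$, take $C=M_N+\frac{\delta+q\beta}{1+q}$ and $A=\frac{\beta-\delta}{1+q}(1+qw^2)+(1-q-\beta+\delta)w$.

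For the inductive step, note that $M=-(|10\rangle-q|01\rangle)(\langle10|-\langle01|)$. This gives $M^2=-(1+q)M$ and $MCM=-\tr(DC)M=0$. The matrix $\tilde M=M+\frac q{1+q}$ satisfies $\tr(D\tilde M)=0$ over the new site. Expanding the products gives
\begin{align*}
\hat R(w/\vartheta)\hat R(w\vartheta)&=\tfrac{1+q^2}{1+q}(1+qw^2)-q(\vartheta+\vartheta^{-1})w+(1-q)(1-w^2)\tilde M,\\
\hat R(w/\vartheta)C\hat R(w\vartheta)&=\tfrac{1-q}{1+q}(1-q^2w^2)C+(1-w/\vartheta)(1-qw\vartheta)\tilde MC+(1-qw/\vartheta)(1-w\vartheta)C\tilde M .
\end{align*}
The matrix $A$ commutes with $M$, and the scalar coefficients of $\tilde MC$ and $C\tilde M$ are $1$-balanced. The claim for $n+1$ follows by collecting the terms with and without $\tilde M$.

Taking $n=N$, we find that
\[
\frac{d(w)T(w;\theta)}{1-qw^2}=(1+q)a_0(w)A+(1-w^2)(1-q^2w^2)\tr_*(YC)
\]
is $(N+2)$-balanced. Next we evaluate $T$ at three points.

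At $w=\pm1$, Lemma \ref{YBE} gives $U=1$, and Lemma \ref{fish} then gives $T=1$. At $w=-1$ we assume here that $\kappa_0(-1)\kappa_N(-1)\ne0$. The proposition extends to the remaining rates by continuity.

At $w=0$, we have $R=1+M$ and $K_N=1+M_N/\beta$. Following a particle that starts on the auxiliary site, we find for all row vectors $v$ and column vectors $v'$ that
\[
(\langle1|\otimes v)\,U(0)=\langle0|\otimes v,\qquad U(0)\,(|1\rangle\otimes v')=\rho q^N|0\rangle\otimes v'.
\]
For the second identity, each of the $N$ sites contributes a factor $q$, on the way out if it is empty and on the way back if it is occupied. Also $\tilde K(0)_{00}=0$, $\tilde K(0)_{01}=\zeta$ and $\tilde K(0)_{10}=\gamma/(q\alpha\zeta)$. Hence $T(0;\theta)=\zeta+\phi(0)/\zeta$.

Finally, $(d+d^\vee)/(1-qw^2)$ is an $(N+2)$-balanced polynomial. So $d\cdot(T-1-\phi)/(1-qw^2)$ is $(N+2)$-balanced. It vanishes at $\pm1$, and hence at $\pm1/q$. We define $\Theta$ to be its quotient by $(1-w^2)(1-q^2w^2)$. Then $\Theta(0)=\alpha\beta\,(T(0;\theta)-1-\phi(0))=p_{N+1}$. \qed

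\subsubsection{Proof of Proposition \ref{Special}}

On the $N+1$ sites $*,1,\dots,N$, the matrix $U(w;x)$ is the product along a walk from $(w,x)$ to $(1/w,x)$. The corresponding signed permutation commutes with $s_1,\dots,s_N$. Hence
\[
T(w;\theta)G(x)=G(x)T(w;x).
\]
Now put $w=x_1$. The first factor of $U(x_1;x)$ is the identity, and the last is $R_*(x_1^2)$. The factors in between form the product along a walk from $x$ to $s_0x$ that uses only $s_1,\dots,s_N$. By Lemma \ref{fish}, $G(x)T(x_1;x)=G(s_0x)K_0(x_1)$. Since $\phi(x_1)=0$, this proves (\ref{key}). Applying (\ref{key}) at $x$ and at $s_0x$ gives $\bL_\theta(1/x_1)\bL_\theta(x_1)=1$.

By (\ref{key}), each $\bL_\theta(\theta_j)$ is the product along a closed walk from $\theta$. An element of the affine Weyl group that fixes a generic $\theta$ is a translation, so these $N$ matrices commute. The polynomial $\Theta$ is determined by interpolation from them and from the scalar $\Theta(0)$. Its coefficients therefore commute. \qed

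\subsubsection{Proof of Theorem \ref{Func}}

Let $\theta\to(1,\dots,1)$ through generic values. The polynomials $((1-w)(1-qw))^{k-1}w^{N+1-k}$, $1\le k\le N+1$, form a basis of the $N$-balanced polynomials. So Propositions \ref{Poly} and \ref{Special} define commuting matrices $\bp_k$ such that
\begin{equation}\label{lim}
\bL_\theta(w)\to\Lambda(w;\bp)\quad\text{uniformly near }w=1.
\end{equation}
The function $\bL_\theta(w)\bL_\theta(1/w)-1$ has a double zero at $1$ and vanishes at the $2N$ points $\theta_j^{\pm1}$. Its limit vanishes to order $2N+2$ at $1$. Thus $P_k(\bp)=0$ for $k\le N$.

At $\theta=(1,\dots,1)$ we have $U'(1)=-\frac2{1-q}(M_*+M_1+\cdots+M_N)$. Differentiating Lemma \ref{fish} at $w=1$ then gives $T'(1)=-\frac2{1-q}L$. On the other hand, $\phi'(1)=0$ and $\Lambda'(1;p)=-\frac2{1-q}p_1$. Hence $\bp_1=L$. \qed

\section{Transition probabilities}\label{S3}

In this section, we prove the main result. It is stated in Section \ref{S31}, together with two propositions that imply it. These are proved in Sections \ref{S32} and \ref{S33}, and Section \ref{S34} combines them.

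\subsection{The formula}\label{S31}

Let $\lambda$ be holomorphic near $1$ with $\lambda(1)=1$, and let $b_j,b_j'$ be numbers. For a configuration $\eta$, we define
\begin{equation}\label{I}
I_\eta[\lambda]=\oint\!\cdots\!\oint\prod_{j=1}^N
\bigg[b_j+\frac{b_j'\,\kappa_0(u_j)}{1-u_j^2}\bigg(\lambda(u_j)\prod_{l>j}\frac{(u_l-u_j)(1-qu_ju_l)}{(qu_l-u_j)(1-u_ju_l)}-1\bigg)\bigg]
\frac{\xi(u_j)^{1-j}}{u_j^{\eta_j}(u_j-1)}\frac{du_j}{2\pi i}.
\end{equation}
The contours are the positively oriented circles $|u_j-1|=4^j\varepsilon$, with $\varepsilon$ small. The \emph{right and left eigenfunctions} are the following polynomials in $p$:
\[
\Phi_\eta(p)=I_\eta\big[\Lambda(w;p)\big],\qquad
\Phi^*_\eta(p)=I_\eta\Big[\frac{\kappa_N(w)}{w^2\kappa_N(1/w)}\Lambda(w;p)\Big].
\]
In these two integrals the pair $(b_j,b_j')$ is chosen as follows:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|}
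\hline
 &\eta_j=1&\eta_j=0\\ \hline
\Phi_\eta&(\alpha-\gamma\rho q^{j-1}/\zeta,\ 1)&(\alpha\zeta q^{1-j}-\gamma\rho,\ -\rho)\\ \hline
\Phi^*_\eta&(\alpha\zeta+\alpha\rho q^{N-j},\ \rho q^{N-j})&(\gamma+\gamma\rho q^{N-j}/\zeta,\ 1)\\ \hline
\end{array}
\]
Finally, we put
\[
\Delta=\prod_{i=0}^{N-1}\Delta_i,\qquad \Delta_i=(1+\rho q^i/\zeta)(\alpha\zeta-\gamma\rho q^i),\qquad \ell(k)=k(2N+1-k).
\]

\begin{theorem}\label{Main}
Assume that $\Delta\neq0$. For all configurations $\eta,\eta'$, all $t\geq0$ and all sufficiently large $r$,
\begin{equation}\label{main}
\mathbb E_\eta\big[\zeta^{J(t)}1_{\eta(t)=\eta'}\big]
=\frac1\Delta\oint\!\cdots\!\oint\frac{e^{tp_1}\,\Phi_\eta(p)\,\Phi^*_{\eta'}(p)}{P_1(p)\cdots P_N(p)}\prod_{k=1}^N\frac{dp_k}{2\pi i},
\end{equation}
where $p_k$ runs over the positively oriented circle $|p_k|=r^{\ell(k)}$.
\end{theorem}

The condition $\Delta\ne0$ excludes finitely many $\zeta$. Setting $\zeta=1$ gives the transition probabilities, unless $\alpha\beta=\gamma\delta q^i$ for some $0\le i<N$. In that case they are the average of (\ref{main}) over a small circle around $\zeta=1$. One more Cauchy integral in $\zeta$ gives the joint law of $\eta(t)$ and $J(t)$. The $j$th factor of (\ref{I}) depends on $\eta$ only through $\eta_j$, so sums against product measures can be done factor by factor.

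For example, let $N=1$ and $\gamma=\delta=0$. Then $P_1=(p_1+\alpha)(p_1+\beta)-\alpha\beta\zeta$, $\Delta=\Phi_0=\Phi_1^*=\alpha\zeta$, $\Phi_1=p_1+\alpha$ and $\Phi_0^*=p_1+\beta$. In this case (\ref{main}) is the resolvent formula for a $2\times2$ matrix.

We write $\Res f$ for the integral of $f/(P_1\cdots P_N)$ over the torus in (\ref{main}), with the same normalization. Let $\mathcal A=\mathbb C[p_1,\dots,p_N]/(P_1,\dots,P_N)$. We also define a row vector and a column vector by
\[
\mu=(1,\rho q^{N-1})\otimes\cdots\otimes(1,\rho q)\otimes(1,\rho),\qquad
\nu=\binom{-\rho}{1}^{\otimes N}.
\]

\begin{proposition}\label{Cyc}
For every $\eta$, we have $\mu\,\Phi_\eta(\bp)=\Delta\langle\eta|$ and $\Phi^*_\eta(\bp)\,\nu=\Delta|\eta\rangle$.
\end{proposition}

\begin{proposition}\label{Resid}
The $2^N$ squarefree monomials in $p$ form a basis of $\mathcal A$. For large $r$, the functional $\Res$ does not depend on $r$ and is well defined on $\mathcal A$. Moreover, $\Res\Phi_\eta=\langle\eta|\nu$.
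\end{proposition}

\subsection{Demazure-Lusztig operators of type C and proof of Proposition \ref{Cyc}}\label{S32}

The proof has three steps. We first reach any configuration from $\mu$ or $\nu$ by a word in $M_0,\dots,M_{N-1}$. We then let this word act on spectral parameters, and finally evaluate the result as an integral. Throughout, $c_j=q^{1-\eta_j}$.

\subsubsection{Words that create a configuration}

For a row vector $v$ on one site, a number $z$ and $\epsilon\in\{0,1\}$, one checks that
\begin{equation}\label{pass}
\begin{aligned}
(\langle\epsilon|\otimes v)(q^{1-\epsilon}+M)&=q^{1-\epsilon}\,v\otimes\langle\epsilon|,\\
(q^{1-\epsilon}+M)\Big(|\epsilon\rangle\otimes\binom z1\Big)&=\binom{qz}1\otimes|\epsilon\rangle .
\end{aligned}
\end{equation}
For any number $m$, we also have
\[
(1,m)M_0=(\alpha\zeta-\gamma m)(-1/\zeta,\,1),\qquad
M_0\binom{-m}1=(\zeta+m)\binom{\alpha}{-\gamma/\zeta}.
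\]
With $(b_j,b_j')$ taken from the first and the second row of the table, respectively, it follows that
\[
(1,\rho q^{j-1})(b_j+b_j'M_0)=c_j^{1-j}\Delta_{j-1}\langle\eta_j|,\qquad
(b_j+b_j'M_0)\binom{-\rho q^{N-j}}1=\Delta_{N-j}|\eta_j\rangle .
\]
For $j=N,N-1,\dots,1$ in turn, we create the state $\eta_j$ at site $1$ and move it to site $j$ by (\ref{pass}). This gives
\begin{equation}\label{word}
\begin{aligned}
\Delta\langle\eta|&=\mu\,B_N\cdots B_1,& B_j&=(b_j+b_j'M_0)(c_j+M_1)\cdots(c_j+M_{j-1}),\\
\Delta|\eta\rangle&=B_1^*\cdots B_N^*\,\nu,& B_j^*&=(c_j+M_{j-1})\cdots(c_j+M_1)(b_j+b_j'M_0).
\end{aligned}
\end{equation}

\subsubsection{Action on the spectral parameters}

Given a function $\lambda$, we define the Demazure-Lusztig operators
\[
\cM_if=\frac{x_i-qx_{i+1}}{x_i-x_{i+1}}\big(f(s_ix)-f(x)\big)\quad(1\le i<N),\qquad
\cM_0f=\frac{\kappa_0(x_1)}{1-x_1^2}\big(\lambda(x_1)f(s_0x)-f(x)\big).
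\]
Let $\theta$ be generic, and take $\lambda=\bL_\theta$, whose values commute. To a row vector $v$ and a column vector $v'$ we attach the following functions on $\mathcal O$:
\[
f_v(x)=v\,G(x)^{-1},\qquad g_{v'}(x)=G(1/x)\,v' .
\]
Here $1/x$ is taken entrywise. The definition of $G$ and the identity (\ref{key}) give
\begin{align*}
f_v(s_ix)&=f_{vR_i(x_{i+1}/x_i)}(x),& f_v(s_0x)\bL_\theta(x_1)&=f_{vK_0(x_1)}(x),\\
g_{v'}(s_ix)&=g_{R_i(x_{i+1}/x_i)v'}(x),& \bL_\theta(x_1)g_{v'}(s_0x)&=g_{K_0(x_1)v'}(x)
\end{align*}
for $1\le i<N$. Equivalently,
\[
f_{vM_i}=\cM_if_v,\qquad g_{M_iv'}=\cM_ig_{v'}\qquad(0\le i<N),
\]
where $\bL_\theta$ multiplies row vectors on the right and column vectors on the left.

We have $\mu M_i=0$ for $1\le i\le N$, so $f_\mu(x)=\mu$. Next, $M_i\nu=0$ for $1\le i<N$ and $M_N\nu=-(\beta+\delta)\nu$. Thus $K_N(w)\nu=\frac{H(w)}{H(1/w)}\nu$ with $H(w)=w\kappa_N(1/w)$, and
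\[
g_\nu(x)=\prod_j\frac{H(x_j)}{H(1/\theta_j)}\,\nu .
\]
Put $\mathcal B_j=(c_j+\cM_{j-1})\cdots(c_j+\cM_1)(b_j+b_j'\cM_0)$. Since $G(\theta)=1$, the identities (\ref{word}) become
\begin{equation}\label{DL}
\Delta\langle\eta|=(\mathcal B_1\cdots\mathcal B_Nf_\mu)(\theta),\qquad
\Delta|\eta\rangle=(\mathcal B_1\cdots\mathcal B_Ng_\nu)(1/\theta),
\end{equation}
each with its own row of the table.

\subsubsection{Evaluation as a contour integral}

Let $h$ be holomorphic and nonzero near $1$, and let $f=h(x_1)\cdots h(x_j)$. Then $(b_j+b_j'\cM_0)f=f\cdot\psi(x_1)$, where
\[
\psi(u)=b_j+\frac{b_j'\kappa_0(u)}{1-u^2}\Big(\lambda(u)\frac{h(1/u)}{h(u)}-1\Big)
\]
is holomorphic near $1$. We write $\psi(x_1)=\oint\frac{(x_1/u)^{\eta_j}}{u-x_1}\psi(u)\frac{du}{2\pi i}$. For $1\le i<j$, the operator $\cM_i$ commutes with multiplication by $f$, and
\[
(q^{1-\epsilon}+\cM_i)\frac{x_i^\epsilon}{u-x_i}=\frac{qu-x_i}{u-x_i}\cdot\frac{x_{i+1}^\epsilon}{u-x_{i+1}}\qquad(\epsilon=0,1).
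\]
Therefore
\[
\mathcal B_jf=\oint\bigg[\prod_{i<j}h(x_i)\frac{qu-x_i}{u-x_i}\bigg]\,h(x_j)\frac{(x_j/u)^{\eta_j}}{u-x_j}\,\psi(u)\frac{du}{2\pi i}.
\]
The integrand is again a product in $x_1,\dots,x_{j-1}$, so we can iterate on nested circles.

We start from $h=1$ for $f_\mu$ and from $h=H$ for $g_\nu$. At step $j$, the initial function $h(x)$ has been multiplied by $\prod_{l>j}\frac{qu_l-x}{u_l-x}$. The ratio $h(1/u_j)/h(u_j)$ then produces the product over $l>j$ in (\ref{I}). For $g_\nu$ it also produces the factor $\kappa_N(u_j)/(u_j^2\kappa_N(1/u_j))$.

The resulting integrals are continuous as $\theta\to(1,\dots,1)$, by (\ref{lim}). At $x=(1,\dots,1)$, each $u_l$ collects the factor $\frac{qu_l-1}{u_l-1}=\xi(u_l)^{-1}$ exactly $l-1$ times. So the right sides of (\ref{DL}) converge to $\mu\Phi_\eta(\bp)$ and $\Phi^*_\eta(\bp)\nu$. \qed

\subsection{Proof of Proposition \ref{Resid}}\label{S33}

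We put $p_0=1$ and give $p_k$ the weight $\ell(k)$ for $0\le k\le N$. Recall that $p_{N+1}$ is a constant. We will use the identity
\begin{equation}\label{conc}
\ell(i)=\ell(k)+(2N+1-2k)(i-k)-(i-k)^2 .
\end{equation}

For $1\le k\le N$, the coefficient of $p_k$ in $\Lambda$ is $2\xi^k(1+O(\xi))$ as $w\to1$. Hence $P_k$ is a combination of monomials $p_ip_j$ with $0\le i,j\le N$ and $i+j\le2k$, and $p_k^2$ has coefficient $1$. By (\ref{conc}), all the other monomials have weight less than $2\ell(k)$.

The leading monomials $p_k^2$ are pairwise coprime. So $P_1,\dots,P_N$ form a Gr\"obner basis, and the squarefree monomials form a basis of $\mathcal A$.

If $|p_k|=r^{\ell(k)}$ and $|p_i|\le r^{\ell(i)}$ for all $i$, then $P_k=p_k^2(1+O(1/r))$. It follows that $\Res$ is independent of large $r$. Cauchy's theorem in the variable $p_k$ gives $\Res(fP_k)=0$ for every polynomial $f$. Letting $r\to\infty$, we also see that $\Res(p_1\cdots p_N)=1$, and that $\Res$ vanishes on monomials of weight less than $\ell(1)+\cdots+\ell(N)$.

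Now we expand $\Phi_\eta$ by choosing from the $j$th bracket of (\ref{I}) the term containing $p_{i_j}$, where $0\le i_j\le N$. The coefficient of that term is $O(|u_j-1|^{i_j-1})$, since the products over $l>j$ are bounded on nested circles. Shrink the first $m$ circles by a common factor $\tau\to0$. The integral does not change, and it is $O(\tau^{\sum_{j\le m}(i_j-j)})$. So it vanishes unless
\[
\sum_{j\le m}(i_j-j)\le0\qquad\text{for all }m .
\]
The numbers $2N+1-2j$ are positive and decreasing. Summation by parts and (\ref{conc}) therefore give $\sum_j\ell(i_j)<\sum_j\ell(j)$, unless $i_j=j$ for all $j$. Only this last choice contributes to $\Res\Phi_\eta$.

For this choice we integrate over $u_1,u_2,\dots$ in turn. The coefficient of $p_j$ in the $j$th bracket is $b_j'\xi(u_j)^{j-1}$ times a function that equals $1$ at $u_j=1$. Each integration is thus a simple residue with value $b_j'$. Hence
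\[
\Res\Phi_\eta=\prod_jb_j'=(-\rho)^{\#\{j:\eta_j=0\}}=\langle\eta|\nu .
\]
This proves the proposition. \qed

\subsection{Proof of Theorem \ref{Main}}\label{S34}

By Theorem \ref{Func}, the maps $f\mapsto\mu f(\bp)$ and $f\mapsto f(\bp)\nu$ are well defined on $\mathcal A$. They are onto by Proposition \ref{Cyc}. Since $\dim\mathcal A=2^N$, both are bijections, and the $\Phi_\eta$ form a basis of $\mathcal A$.

Propositions \ref{Cyc} and \ref{Resid} show that
\[
\mu\,f(\bp)\,\nu=\Delta\Res f
\]
for $f=\Phi_\eta$, and hence for every polynomial $f$. We take $f=\Phi_\eta\,p_1^n\,\Phi^*_{\eta'}$. Since $\bp_1=L$, we obtain
\[
\Delta^2\langle\eta|L^n|\eta'\rangle=\Delta\Res\big(p_1^n\Phi_\eta\Phi^*_{\eta'}\big).
\]
Multiplying by $t^n/n!$, summing over $n$ and using (\ref{FK}) gives (\ref{main}). \qed

\section{The spectrum and the current}\label{S4}

This section contains the two applications. From now on, $d$, $d^\vee$ and $\phi$ are taken at $\theta=(1,\dots,1)$. In particular, $\phi(w)=O((1-w)^{2N+1})$ as $w\to1$. By a \emph{solution} we mean a common zero of $P_1,\dots,P_N$.

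\subsection{Completeness of the Bethe ansatz}

\begin{theorem}\label{Spec}
\begin{enumerate}
\item[(a)] For every $\zeta\ne0$, the eigenvalues of $L$ are the first coordinates of the $2^N$ solutions, both counted with multiplicity. If $\Delta\neq0$ and $p$ is a solution, then $(\Phi_\eta(p))_\eta$ and $(\Phi^*_\eta(p))_\eta$ are nonzero right and left eigenvectors.
\item[(b)] For every solution $p$ there are a constant $c$ and a nonzero polynomial $Q(w)$ of degree at most $N$ in $qw+1/w$ such that
\begin{equation}\label{TQ}
\big(\Lambda(w;p)+\phi(w)\big)Q(w)=Q(w/q)+\phi(w)Q(qw)+c\,\frac{(1-w^2)(1-qw^2)(1-w)^{2N}}{w^N\kappa_0(w)\kappa_N(w)} .
\end{equation}
If $\Delta\ne0$ and $\zeta\notin\{1,q,\dots,q^{N-1}\}$, then $Q$ has degree $N$ and is unique up to a scalar. Conversely, if (\ref{TQ}) holds with $Q|_{w=1}\ne0$, then $p$ is a solution.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Suppose first that $\Delta\neq0$. The bijection $f\mapsto\mu f(\bp)$ identifies $L$ with multiplication by $p_1$ on $\mathcal A$, which gives the statement on eigenvalues. The matrix of this multiplication in the squarefree basis is continuous in $\zeta$, so the statement holds for all $\zeta\neq0$.

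By the same bijection, the following identities hold in $\mathcal A$:
\[
p_1\Phi_\eta=\sum_{\eta'}\langle\eta|L|\eta'\rangle\Phi_{\eta'},\qquad \sum_\eta\mu|\eta\rangle\,\Phi_\eta=\Delta .
\]
Evaluating them at a solution gives a nonzero right eigenvector. The bijection $f\mapsto f(\bp)\nu$ gives the left eigenvector in the same way.

(b) Note that $Q(w/q)=Q(1/w)$. Put $Z(w)=\Lambda(w)Q(w)-Q(1/w)$. For a solution $p$,
\[
\Lambda(w)Z(1/w)=-Z(w)+O((1-w)^{2N+2}).
\]
So the order of $Z$ at $1$ is odd or at least $2N+2$. We choose $Q\ne0$ so that the $N$ Taylor coefficients of $Z$ of orders $1,3,\dots,2N-1$ vanish. Then $Z=O((1-w)^{2N+1})$.

Now multiply $(\Lambda+\phi)Q(w)-Q(w/q)-\phi Q(qw)$ by $d(w)/((1-qw^2)w^{N+2})$. The result is a polynomial in $y=qw+1/w$ of degree at most $N+2+\deg Q$. It vanishes to order $2N+1$ at $w=1$, and it vanishes at $w=-1$. It therefore equals $c\,(y-1-q)^{2N+1}(y+1+q)$, which is (\ref{TQ}).

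If $\deg Q=n<N$, then $c=0$. Letting $w\to0$ in (\ref{TQ}) gives $\zeta+\phi(0)/\zeta=q^n+\phi(0)q^{-n}$, so that $\zeta=q^n$ or $\Delta=0$. This proves the claim on the degree. Uniqueness follows, because two independent choices of $Q$ have a nonzero combination of lower degree.

Conversely, if $Q|_{w=1}\ne0$, then (\ref{TQ}) gives $\Lambda(w)=Q(1/w)/Q(w)+O((1-w)^{2N+1})$. By (\ref{Pk}), $p$ is a solution.
\end{proof}

\subsection{Cumulants of the current}

Write $\kappa_0(w)\kappa_N(w)=\alpha\beta\prod_{i=1}^4(1+a_iw)$, and assume that all $|a_i|<1$. This is the maximal current phase. With $(x;q)_\infty=\prod_{k\geq0}(1-xq^k)$, put
\[
F(w)=\frac{(2-w-w^{-1})^N(w^2;q)_\infty(w^{-2};q)_\infty}{\prod_{i=1}^4(-a_iw;q)_\infty(-a_i/w;q)_\infty}.
\]
Let $\mathsf X$ be the linear operator with $\mathsf X1=0$ and $\mathsf Xw^k=\frac{2q^{|k|}}{1-q^{|k|}}w^k$ for $k\neq0$. Consider the equation
\begin{equation}\label{W}
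e^{2W}=1+BFe^{-\mathsf XW}
\end{equation}
in the Banach algebra of Laurent series that converge absolutely on a thin closed annulus around the unit circle. For small real $B$, the implicit function theorem gives a unique small solution $W=\sum_kW_kw^k$. It is real analytic in $B$ and satisfies $W_k=W_{-k}$. Since $F\geq0$ on the unit circle, $B\mapsto W_0$ is invertible near $0$.

\begin{theorem}\label{Cum}
For small real $B$ and any initial configuration,
\[
\lim_{t\to\infty}\frac1t\log\mathbb E\big[e^{W_0J(t)}\big]=-(1-q)\sum_{k\geq1}kW_k .
\]
\end{theorem}
\begin{proof}
We use the Wronskian relation of \cite{LP} to construct a solution, and then apply Theorem \ref{Spec}. We may assume that $B\neq0$. Put $\zeta=e^{W_0}$ and $h(w)=\exp\sum_{k\geq1}\frac{2W_k}{1-q^k}w^k$. Then (\ref{W}) reads
\begin{equation}\label{Wr}
\zeta^2h(w)h(1/w)-h(qw)h(q/w)=BF(w).
\end{equation}
The function $h$ has no zeros in the unit disc. So (\ref{Wr}) continues $\kappa_0\kappa_Nh$ holomorphically to $|w|<1/q$. Define
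\[
\tau(w)=\frac{\zeta h(w)+\zeta^{-1}\phi(w)h(q^2w)}{h(qw)} .
\]
Then $d(w)\tau(w)$ is holomorphic for $|w|<1/q$.

A direct computation gives $F(w)=\phi(w)F(qw)$. Using this and (\ref{Wr}) at $w$ and at $qw$, we obtain for $1<|w|<1/q$
\[
B\,\tau(w)F(qw)=\zeta^3h(w)h(1/qw)-\zeta^{-1}h(q^2w)h(q/w).
\]
The right side is invariant under $w\to1/qw$. Hence $\tau(w)=\phi(w)\tau(1/qw)$, that is,
\[
(d\tau)(w)=-(qw^2)^{N+3}(d\tau)(1/qw).
\]
It follows that $d\tau$ is a polynomial and that $d\tau/(1-qw^2)$ is $(N+2)$-balanced.

Since $F(\pm1)=0$, (\ref{Wr}) gives $\tau(\pm1)^2=1$. So $\tau(\pm1)=1$ for small $B$. Also $\tau(0)=\zeta+\phi(0)/\zeta$. By the last paragraph of the proof of Proposition \ref{Poly}, $\tau=\phi+\Lambda(\,\cdot\,;p)$ for some $p\in\mathbb C^N$.

Near $w=1$ we have $\Lambda(w;p)=\zeta h(w)/h(qw)+O((1-w)^{2N+1})$ and $F(w)=O((1-w)^{2N+2})$. By (\ref{Wr}) and (\ref{Pk}), $p$ is a solution. Theorem \ref{Spec} then shows that
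\[
p_1=-\tfrac{1-q}2\Lambda'(1;p)=-(1-q)\sum_{k\geq1}kW_k
\]
is an eigenvalue of $L$. It tends to $0$ as $B\to0$, and $0$ is a simple eigenvalue at $\zeta=1$. So for small $B$ it is the Perron-Frobenius eigenvalue, which equals the stated limit by (\ref{FK}).
\end{proof}

\end{document}
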